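\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Exal}{Exal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\sh}{\mathrm{sh}}

\title{Artin's criterion without excellence}
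\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the coherent functor form of Artin's algebraicity criterion over every scheme whose local rings have finite Krull dimension, in particular over every locally noetherian scheme. In place of excellence, formal objects are required to be effective along finitely generated ideals that need not be maximal. With effectivity only at maximal ideals, the criterion holds over a locally noetherian scheme exactly when its local rings are G-rings. The new criterion holds over a valuation ring exactly when its prime ideals satisfy the descending chain condition.
\end{abstract}
\maketitle

\section*{Introduction}
M.~Artin's criterion for algebraicity \cite[Thm.~5.3]{Art74} and its successors need a base on which Artin approximation is available. J.~Hall's version \cite[Thm.~A]{Hal}, for instance, is stated over an excellent scheme. We show that, once effectivity is imposed along non-maximal ideals, the base need be neither excellent nor noetherian.

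\begin{mainthm}\label{thm:A}
Fix a scheme $S$ whose local rings have finite Krull dimension. A category $X$ fibered in groupoids over $\mathbf{Sch}/S$ is an algebraic stack, locally of finite presentation over $S$, precisely when it has the six properties below.
\begin{enumerate}
\item \emph{[Stack]} $X$ satisfies \'etale descent.
\item \emph{[Limit preservation]} The functor $\varinjlim X(B_j)\to X(\varinjlim B_j)$ is an equivalence for every filtered system of rings over $S$.
\item \emph{[Homogeneity]} The functor $X(B\times_CC')\to X(B)\times_{X(C)}X(C')$ is an equivalence whenever $B\to C\leftarrow C'$ are maps of rings over $S$ and $C'\to C$ is surjective with nilpotent kernel.
\item \emph{[Effectivity]} Let $B$ be a local ring over $S$, complete with respect to a finitely generated proper ideal $J$. Then
\[
\varinjlim_C X(\widehat C)\to\varinjlim_C\varprojlim_n X(C/J^nC)
\]
is an equivalence. Here $C$ runs over the local-\'etale $B$-algebras inside a strict henselization of $B$, and $\widehat C$ is the $J$-adic completion.
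\item \emph{[Automorphisms and deformations]} The functors $\Aut_{X/S}(\xi,-)$ and $\Def_{X/S}(\xi,-)$ are coherent whenever $\xi\in X(T)$, with $T$ affine and locally of finite presentation over $S$.
\item \emph{[Obstructions]} Each such $\xi$ has a coherent $n$-step obstruction theory for some $n$.
\end{enumerate}
If $S$ is locally noetherian, then \emph{(4)} is needed only for noetherian $B$. If, moreover, the local rings of $S$ are G-rings, then it is needed only when $B/J$ is artinian and locally of finite type over $S$.
\end{mainthm}

Conditions (1)--(3), (5) and (6) are those of \cite[Thm.~A]{Hal}, and the last sentence recovers that theorem. Every locally noetherian scheme satisfies the hypothesis on $S$. So does the spectrum of a valuation ring of finite rank, or of the absolute integral closure of a noetherian domain.

For locally noetherian $S$, it is enough in (4) that $X(B)\to\varprojlim X(B/J^n)$ be an equivalence for all $J$-adically complete noetherian local rings $B$. Effectivity is usually deduced from Grothendieck's existence theorem, which holds in this generality. The passage from $B$ to $C$ makes (4) necessary with no separation hypothesis on $X$.

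One would like to keep effectivity at maximal ideals only, or to allow every scheme $S$. Both are impossible.

\begin{mainthm}\label{thm:B}
\leavevmode
\begin{enumerate}
\item[(i)] Fix a locally noetherian scheme $S$ with a local ring that is not a G-ring. There is a non-algebraic sheaf $X$ that satisfies \emph{(1)--(3)}, \emph{(5)} and \emph{(6)}, and has $X(B)=\varprojlim X(B/\m^n)$ for every complete noetherian local ring $(B,\m)$ over $S$.
\item[(ii)] Fix a valuation ring $V$. Conditions \emph{(1)--(6)} imply algebraicity over $\spec V$ if and only if the primes of $V$ satisfy the descending chain condition. If they do not, there is a counterexample with $X(\varprojlim B_n)=\varprojlim X(B_n)$ for every sequence $B_1\leftarrow B_2\leftarrow\cdots$ of surjections of $V$-algebras with nilpotent kernels.
\end{enumerate}
\end{mainthm}

Thus \cite[Thm.~A]{Hal} holds verbatim over a locally noetherian scheme if and only if its local rings are G-rings. We do not know whether the descending chain condition on primes can replace finite dimension in Theorem~\ref{thm:A} in general.

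The following result takes the place of Artin approximation.

\begin{mainthm}\label{thm:C}
Fix a ring $A$ of Krull dimension at most $d$, and set $N=(d+1)(2d+5)$. For $0\le i\le N$, let $B_i=P_i/J_i$, where $P_i$ is a polynomial $A$-algebra in finitely many variables and $J_i$ is finitely generated. Suppose given $A$-algebra maps $B_{i+1}\to B_i$, each of which lifts to the $J_i$-adic completion of $P_i$. Then $B_N\to B_0$ factors through a smooth $A$-algebra.
\end{mainthm}

Over a G-ring a single map already factors in this way, by D.~Popescu's theorem. Theorem~\ref{thm:C} compensates for bad formal fibers by passing to a completion a bounded number of times. Its proof uses Popescu's theorem only over fields.

To apply it, we consider pairs $(I,\xi)$, where $I$ is an ideal of a local ring $R$ and $\xi\in X(R/I)$ extends to no larger quotient of $R$. If $X$ were a closed subscheme of an affine space, minimally embedded at a point, these pairs would arise by pulling $X$ back along $R$-points of the affine space. Accordingly, we show that they deform without obstruction. A variant of Theorem~\ref{thm:C} then produces such a pair with $R$ essentially smooth over $S$, and $\spec R/I$ spreads out to a chart of $X$.

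\subsection*{Relation with other work}
B.~Conrad and J.~de Jong \cite{CJ} extended Artin's algebraization theorem \cite{Art69} to excellent bases. The criterion of J.~Hall and D.~Rydh \cite{HR} weakens (3), (5) and (6), again over an excellent base; we do not weaken these conditions here. The Stacks Project \cite[Artin's Axioms]{SP} and M.~Emerton and T.~Gee \cite{EG} allow a locally noetherian base whose local rings at points of finite type are G-rings. To our knowledge this is the weakest hypothesis on the base in the literature, and we claim no novelty for the last sentence of Theorem~\ref{thm:A}. Completions along non-maximal ideals occur in the algebraization theorem for pairs of \cite{AHHR}, over an excellent base. A strong form of effectivity is used in \cite[Tag 0CXR]{SP} for a different purpose, namely openness of versality.

The use of $\Exal$ and of coherent functors is taken from H.~Flenner \cite{Fle} and from \cite{Hal}, and the bootstrapping of the diagonal from \cite[\S7]{Hal}. Proposition~\ref{prop:pres} is in the spirit of \cite{Gro} and \cite{Wis}. Maximal pairs are modelled on M.~Schlessinger's construction of a hull \cite{Sch}. Proposition~\ref{prop:glue} uses Newton's method in the manner of J.-C.~Tougeron and R.~Elkik \cite{Elk}. Theorem~\ref{thm:B}(i) rests on a theorem of C.~Rotthaus \cite{Rot}. Increasing unions of closed subschemes, as in Theorem~\ref{thm:B}(ii), already serve as counterexamples in \cite[\S5]{Art69}.

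\subsection*{Outline}
In \S\ref{sec:ext}, we give a presentation of $\Exal$ and deduce openness of versality over any ring. Maximal pairs are the subject of \S\ref{sec:pairs}. In \S\ref{sec:desing}, which does not involve stacks, we prove Theorem~\ref{thm:C}. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in \S\ref{sec:A} and \S\ref{sec:B}.

\subsection*{Assumptions, conventions, and notations}
Algebraic stacks are those of \cite{SP}. We write $X(B)$ for $X(\spec B)$. Complete rings are separated. A \emph{local-\'etale} algebra over a local ring is the localization of an \'etale algebra at a prime over the maximal ideal. A functor on modules is \emph{coherent} if it is the cokernel of a map $\Hom(K_2,-)\to\Hom(K_1,-)$, with $K_1$ and $K_2$ arbitrary modules. For $\Aut$, $\Def$, $\Der$, $\Exal$ and multi-step obstruction theories, see \cite[\S\S2, 6]{Hal}. We cite that paper by the numbering of its version of April 2013. \emph{Popescu's theorem} states that a regular map of noetherian rings is a filtered colimit of smooth maps \cite[Tag 07GC]{SP}.

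\section{Extensions}\label{sec:ext}
Fix an arbitrary ring $A$, set $S=\spec A$, and let $X$ satisfy (1)--(3). An \emph{$X$-ring} is an $A$-algebra $C$ with an object of $X(C)$. Morphisms of $X$-rings are opposite to morphisms of $X$-schemes. An $X$-ring is \emph{finitely presented} if it is so as an $A$-algebra.

An \emph{$X$-extension} of $C$ by a module $M$ is a surjection of $X$-rings $E\to C$ with square-zero kernel $M$. Their isomorphism classes form the group $\Exal_X(C,M)$, whose zero is the trivial extension $C[M]$. An extension is trivial if and only if it has a section in $X$-rings. By (3), fiber products of $X$-rings along surjections with nilpotent kernel exist, and they are computed on the underlying rings. See \cite[Lem.~1.4, Lem.~2.2, Prop.~2.3]{Hal}.

If $C_1$ is a localization of $C$ and $M$ is a $C_1$-module, then
\begin{equation}\label{eq:loc}
\Exal_X(C_1,M)=\Exal_X(C,M),
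\end{equation}
because $E\mapsto E\times_{C_1}C$ and localization are mutually inverse.

\begin{lem}\label{lem:coh}
Conditions \emph{(5)} and \emph{(6)} imply the following.
\begin{enumerate}
\item[(Coh)] For every finitely presented $X$-ring $C$, the functors $\Der_X(C,-)$ and $\Exal_X(C,-)$ are coherent.
\end{enumerate}
\end{lem}
\begin{proof}
Coherent functors are closed under kernels, cokernels and extensions \cite[Prop.~2.1]{Aus}. By \cite[Prop.~6.5]{Hal}, there is an exact sequence of functors on $C$-modules
\[
0\to\Aut_{X/S}\to\Der_X\to\Der_S\to\Def_{X/S}\to\Exal_X\to\Exal_S .
\]
A polynomial presentation of $C$ shows that $\Der_S$ and $\Exal_S$ are coherent. By (6), the image of the last arrow is an iterated kernel of maps of coherent functors, so it is coherent. The claim now follows from (5).
\end{proof}

For the rest of this section and in \S\ref{sec:pairs}, we assume (Coh). Call an $X$-extension $E\to C$ \emph{versal} if it maps, over $C$, to every $X$-extension of $C$. Equivalently, its class generates the functor $\Exal_X(C,-)$. An extension that maps to a versal one is versal.

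\begin{lem}\label{lem:versal}
Every finitely presented $X$-ring $C$ has a finitely presented versal extension.
\end{lem}
\begin{proof}
A versal extension $E$ exists by (Coh). Write it as a filtered colimit of finitely presented $A$-algebras $E_\lambda$ that surject onto $C$. The kernel $L_\lambda$ of $E_\lambda\to C$ is finitely generated, so we may replace $E_\lambda$ by $E_\lambda/L_\lambda^2$. By (2), the $X$-structure of $E$ descends to some $E_\lambda$, which is then versal.
\end{proof}

\begin{prop}\label{prop:pres}
Fix a localization $C$ of a finitely presented $X$-ring. There are a finitely generated $C$-module $N$, a finite free $C$-module $P$, a map $\partial:N\to P$, and a class $\eta\in\Exal_X(C,N)$ such that
\[
\Hom_C(P,M)\xrightarrow{\ \partial^*\ }\Hom_C(N,M)\xrightarrow{\ \varphi\mapsto\varphi_*\eta\ }\Exal_X(C,M)\to0
\]
is exact for all $M$. If $(C,\m)$ is local, we may take $\partial(N)\subseteq\m P$.
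\end{prop}
\begin{proof}
For any $X$-ring $E$, the functor $\Der_X(E,-)$ is left exact. Indeed, a short exact sequence $0\to M'\to M\to M''\to0$ gives $E[M']=E[M]\times_{E[M'']}E$. Suppose that $E$ is finitely presented. Then $\Der_X(E,-)$ is presented by a map $K_1\to K_2$, with kernel $\Omega$ say. Restriction to $\Omega$ gives a map $\Der_X(E,-)\to\Hom_E(\Omega,-)$ of left exact functors. It is bijective on injective modules, hence an isomorphism. Since $\Der_X(E,-)$ preserves filtered colimits \cite[Prop.~3.4(1)]{Hal}, the module $\Omega$ is finitely presented.

For the first assertion we may assume, by \eqref{eq:loc}, that $C$ is finitely presented. Let $E$ be a versal extension of $C$ with ideal $N_E$. For a $C$-module $M$, an element of $\Der_X(E,M)$ is a map of $X$-rings $E\to C[M]$ over $C$. This is the same as a linear map $\varphi:N_E\to M$ with a trivialization of $\varphi_*E$. Hence the complex
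\[
\mathcal K_E(M)=[\Der_X(E,M)\to\Hom_C(N_E,M)]
\]
has kernel $\Der_X(C,M)$ and cokernel $\Exal_X(C,M)$. In particular, a map of versal extensions induces a quasi-isomorphism of these complexes.

Take $E$ finitely presented. On $C$-modules, $\Der_X(E,-)$ is corepresented by the finitely presented module $F=\Omega\otimes_EC$, with a universal map $E\to C[F]$. Choose a surjection $P\to F$ with $P$ finite free, and set $E_1=E\times_{C[F]}C[P]$. This is a versal extension of $C$ by the finitely generated module $N=N_E\times_FP$. Let $\eta$ be its class and $\partial:N\to P$ the projection. The map $E_1\to C[P]$ factors the quasi-isomorphism $\mathcal K_E(M)\to\mathcal K_{E_1}(M)$ as
\[
[\Hom(F,M)\to\Hom(N_E,M)]\to[\Hom(P,M)\to\Hom(N,M)]\to\mathcal K_{E_1}(M).
\]
Now $[N\to P]\to[N_E\to F]$ is a quasi-isomorphism. So for injective $M$ the first arrow above is a quasi-isomorphism, and therefore so is the second. Thus $\Hom(P,M)\to\Der_X(E_1,M)$ is bijective for injective $M$, and by left exactness for all $M$. This gives the exact sequence.

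Finally, if $C$ is local and $\partial(N)\not\subseteq\m P$, then $\partial$ has the identity of $C$ as a direct summand. Removing it lowers the rank of $P$ and does not change the cokernel of $\partial^*$.
\end{proof}

\begin{cor}\label{cor:open}
Fix a finitely presented affine $X$-scheme $U$ and a point $u\in U$ with $\Exal_X(U,\kappa(u))=0$. Then an affine open neighborhood of $u$ is formally smooth over $X$, in the sense of \cite[Defn.~4.1]{Hal}.
\end{cor}
\begin{proof}
The hypothesis says that $\partial\otimes\kappa(u)$ is injective. After shrinking $U$, lift a basis of $N\otimes\kappa(u)$ to a surjection $\mathcal O_U^r\to N$. Its composite with $\partial$ is split injective near $u$, so $\partial$ is split injective near $u$. By \eqref{eq:loc}, $\Exal_X(U',-)=0$ for an affine neighborhood $U'$ of $u$. This implies formal smoothness \cite[Lem.~4.3(1)]{Hal}.
\end{proof}

\section{Maximal pairs}\label{sec:pairs}
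We keep the assumptions of \S\ref{sec:ext}.

\begin{defn}
Fix a local $A$-algebra $(R,\m)$. A \emph{pair} $(I,\xi)$ on $R$ consists of an ideal $I\subseteq\m$ and an object $\xi\in X(R/I)$. A pair $(I',\xi')$ \emph{extends} it if $I'\subseteq I$ and $\xi'|_{R/I}\cong\xi$. The pair $(I,\xi)$ is \emph{maximal} if every pair extending it has $I'=I$. The \emph{pullback} of $(I,\xi)$ along a local map $R\to R'$ is $(IR',\xi|_{R'/IR'})$.
\end{defn}

Every pair $(0,\xi)$ is maximal. The ideal of a maximal pair is finitely generated, by (2).

\begin{lem}\label{lem:pairs}
Fix a maximal pair $(I,\xi)$ on $(R,\m)$.
\begin{enumerate}
\item[(a)] Let $E$ be an $X$-extension of $R/I$ by a module $M$ with $\m M=0$. Then every $A$-algebra map $R\to E$ over $R/I$ kills $I$.
\item[(b)] The pullback of $(I,\xi)$ along any local map $R\to R'$ is maximal.
\item[(c)] If $R$ is a filtered colimit of local $A$-algebras $R_\lambda$ along local maps, then $(I,\xi)$ is the pullback of a maximal pair on some $R_\lambda$.
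\end{enumerate}
\end{lem}
\begin{proof}
For (a), suppose not. Choose a linear form $\mu:M\to R/\m$ that is nonzero on the image of $I$. Then $R\to E/\ker\mu$ is surjective, with kernel strictly contained in $I$. This contradicts maximality.

For (b), suppose that the pullback is not maximal. As $IR'$ is finitely generated, the pullback extends to an ideal $I'$ such that $IR'/I'$ is the residue field of $R'$. Apply (a) to $E=R/I\times_{R'/IR'}R'/I'$. It shows that $I$ maps into $I'$, which is absurd.

For (c), let $f_1,\dots,f_r$ be a minimal set of generators of $I$. By (2), we may descend them and $\xi$ to a pair $(I_\lambda,\xi_\lambda)$ on some $R_\lambda$, with $I_\lambda$ generated by $r$ elements. Suppose that this pair extends to an ideal $I'\subsetneq I_\lambda$. By Nakayama's lemma, the image of $I'$ in $I_\lambda/\m_\lambda I_\lambda$ has dimension less than $r$. So does the image of $I'R$ in $I/\m I$. Then $\xi$ extends to $R/I'R$ and $I'R\ne I$, a contradiction.
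\end{proof}

\begin{prop}\label{prop:first}
Every pair $(K,\xi)$ with $K^2=0$, on a local $A$-algebra $R$, extends to a maximal pair.
\end{prop}
\begin{proof}
By (2), there is a local map of $X$-rings $C\to R/K$, where $C$ is a localization of a finitely presented $X$-ring at a prime. Take $N$, $\partial$ and $\eta$ as in Proposition~\ref{prop:pres}, with $\partial(N)\subseteq\m_CP$. Let $C'$ be the extension with class $\eta$.

Every endomorphism of the $X$-ring $C'$ over $C$ is an automorphism. Indeed, it induces $g:N\to N$ with $g_*\eta=\eta$. So $g-1$ factors through $\partial$, and its image lies in $\m_CN$. Thus $g$ is a surjective endomorphism of a finitely generated module, hence bijective.

The local ring $C'$ is essentially of finite type over $A$. We may write $C'=Q/K_1$, where $Q$ is a local ring of a smooth $A$-algebra and
\begin{equation}\label{eq:min}
dK_1\subseteq\m_Q\Omega_{Q/A}.
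\end{equation}
To arrange this, start with a localized polynomial ring. Then divide by elements of the kernel whose differentials form a basis of the image of the kernel in the cotangent space.

Write $C=Q/K_0$, so that $K_0^2\subseteq K_1$. We claim that the pair on $Q/K_0^2$ defined by $C'$ is maximal. Suppose that it extends to $C''=Q/K_2$, where $K_0^2\subseteq K_2\subseteq K_1$. Then $C''$ is an $X$-extension of $C$, so it receives a map from $C'$. The composite $C'\to C''\to C'$ is an automorphism. Hence the projection $\pi:C''\to C'$ has an $A$-algebra section $\sigma$. The map $1-\sigma\pi$ defines an $A$-derivation $Q\to K_1/K_2$ whose restriction to $K_1$ is the projection. So $K_1/K_2$ is a quotient of $\Omega_{Q/A}$, and by \eqref{eq:min} it equals $\m_Q(K_1/K_2)$. Nakayama's lemma gives $K_1=K_2$, proving the claim.

Since $Q$ is formally smooth over $A$, the map $Q\to C\to R/K$ lifts to $Q\to R$. The lift is local and sends $K_0$ into $K$, so it factors through $Q/K_0^2$. By Lemma~\ref{lem:pairs}(b), the pullback of our pair is maximal, and it extends $(K,\xi)$.
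\end{proof}

\begin{cor}\label{cor:first}
Fix a pair $(K,\xi)$ on a local $A$-algebra $(R,\m)$. There is a finitely generated ideal $I\subseteq K$ with the following properties.
\begin{enumerate}
\item[(a)] If $L\subseteq\m$ is an ideal and the pullback of $(K,\xi)$ to $R/L$ is maximal, then $K\subseteq I+L$.
\item[(b)] If $K^2\subseteq\m I$, then $(K,\xi)$ extends to a maximal pair on $R$ with ideal $I$.
\end{enumerate}
\end{cor}
\begin{proof}
Apply Proposition~\ref{prop:first} on $R/K^2$. We obtain a finitely generated ideal $I\subseteq K$ and an extension $\xi'\in X(R/(I+K^2))$ of $\xi$ that defines a maximal pair on $R/K^2$.

In (a), restricting $\xi'$ modulo $L$ shows that $I+K^2+L=K+L$. The ideal $(K+L)/L$ is finitely generated, so $I+L=K+L$ by Nakayama's lemma.

In (b), we have $I+K^2=I$. If $\xi'$ extends to $R/I'$ with $I'\subseteq I$, then $I'+K^2=I$ by maximality on $R/K^2$. Hence $I'+\m I=I$, and $I'=I$.
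\end{proof}

Finitely generated ideals of a non-noetherian complete ring need not be closed. The next elementary lemma deals with this.

\begin{lem}\label{lem:closure}
Fix a local ring $(R,\m)$, complete with respect to an ideal $J\subseteq\m$. Let $I\subseteq\m$ be a finitely generated ideal and set $\bar I=\bigcap_n(I+J^n)$. Then $\bar I^2\subseteq\m I$.
\end{lem}
\begin{proof}
Let $x,y\in\bar I$ and $I=(f_1,\dots,f_r)$. Write $x=\sum_{n\ge0}x_n$ with $x_n\in I\cap J^n$. Then $x_0y\in\m I$. For $n\ge1$ we have $x_ny\in(I\cap J^n)(I+J^n)\subseteq J^nI$, so $x_ny=\sum_jc_{nj}f_j$ with $c_{nj}\in J^n$. Each series $\sum_{n\ge1}c_{nj}$ converges to an element of $\m$. Hence $xy\in\m I$.
\end{proof}

We now reach the only place where effectivity is used.

\begin{prop}\label{prop:formal}
Assume that $X$ also satisfies \emph{(4)}. Fix a local $A$-algebra $Q$, a finitely generated proper ideal $J\subseteq Q$, and a maximal pair $g$ on $Q/J$. Then there are a local-\'etale $Q$-algebra $Q'$ and a maximal pair on the $J$-adic completion $\widehat{Q'}$ whose pullback to $Q'/JQ'$ is that of $g$.
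\end{prop}
\begin{proof}
We first lift $g$ to compatible maximal pairs on the rings $Q/J^n$. View a maximal pair on $Q/J^n$ as a pair $(K,\xi)$ on $R=Q/J^{n+1}$, with $K$ containing $L=J^n/J^{n+1}$. Corollary~\ref{cor:first}(a) gives $K=I+L$. As $L^2=0$, we get $K^2\subseteq\m I$, and Corollary~\ref{cor:first}(b) provides the lift.

We thus have ideals $I_n\subseteq Q$ with $I_n=I_{n+1}+J^n$, and compatible objects $\xi_n\in X(Q/I_n)$. The ring $B=\varprojlim Q/I_n$ is a quotient of $\widehat Q$, by the Mittag-Leffler condition. Since $J$ is finitely generated, $B$ is $J$-adically complete and $B/J^nB=Q/I_n$ \cite[Tag 09B8]{SP}.

By (4), the system $(\xi_n)$ becomes effective over $\widehat C$ for some local-\'etale $B$-algebra $C$. Lift the local-\'etale $Q/I_1$-algebra $C/JC$ to a local-\'etale $Q$-algebra $Q'$. By formal \'etaleness, there are compatible isomorphisms $Q'/I_nQ'\cong C/J^nC$. In view of Lemma~\ref{lem:pairs}(b), we may replace $Q$ by $Q'$. So we may assume that $(\xi_n)$ is induced by some $\xi\in X(B)$.

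Now let $K=\ker(\widehat Q\to B)$. The pair $(K,\xi)$ on $\widehat Q$ pulls back to our maximal pair on each $Q/J^n$. Let $I$ be as in Corollary~\ref{cor:first}. Part (a) gives $K\subseteq I+J^n\widehat Q$ for all $n$. Hence $K^2\subseteq\m I$, by Lemma~\ref{lem:closure}. Part (b) gives the required pair.
\end{proof}

In this proof (4) was applied only to a quotient $B$ of $\widehat Q$. If $Q$ is noetherian, so is $B$. If in addition $Q/J$ is artinian and of finite type over $A$, so is $B/JB$.

\section{Desingularization of compositions}\label{sec:desing}
Fix a ring $A$. Call an $A$-algebra $B$ \emph{nearly finitely presented} if it is a filtered colimit of \'etale algebras over some finitely presented $A$-algebra $D$. We call $D$ a \emph{model} of $B$. Strict henselizations of finitely presented algebras are examples. In this section, all algebras denoted by $B$, $B'$ or $B_i$ are nearly finitely presented.

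Let $(R,\fa)$ be a henselian pair over $A$. Given a map $B\to R/\fa$, every lift to $R$ of its restriction to $D$ extends uniquely to a lift on $B$. Also, every map from a smooth $A$-algebra to $R/\fa$ lifts to $R$ (\cite{Elk}, \cite[Tag 07M7]{SP}).

\begin{defn}
A map of $A$-algebras $u:B'\to B$ is \emph{liftable} if, for every henselian pair $(R,\fa)$ over $A$ and every $A$-algebra map $B\to R/\fa$, the composite $B'\to R/\fa$ lifts to $R$. It is \emph{nil-liftable} if this holds whenever $\fa$ is nilpotent. It is \emph{liftable over} an $A$-algebra $A'$ if $u\otimes_AA'$ is liftable as a map of $A'$-algebras. It is \emph{admissible} if it is nil-liftable and is liftable over every residue field of $A$.
\end{defn}

All these properties are stable under base change. A map that is liftable over $A'$ and over $A''$ is liftable over $A'\times A''$.

\begin{lem}\label{lem:lift}
Fix $u:B_1\to B_0$ and a model $D$ of $B_1$.
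\begin{enumerate}
\item[(a)] The map $u$ is liftable if and only if $D\to B_0$ factors through a smooth $A$-algebra.
\item[(b)] If $u$ is liftable over a filtered colimit $\varinjlim A_\lambda$, then it is liftable over some $A_\lambda$.
\item[(c)] Suppose that $u$ is liftable over $A/\fc$. For every henselian pair $(R,\fa)$ over $A$ and every map $B_0\to R/\fa$, the composite $B_1\to R/\fa$ lifts to $R/(\fa\cap\fc R)$.
\item[(d)] If $u$ is liftable over $A_\red$ and $v:B_2\to B_1$ is nil-liftable, then $uv$ is liftable.
\end{enumerate}
\end{lem}
\begin{proof}
In (a), sufficiency follows from the remarks above. Conversely, choose a surjection onto $B_0$ from a polynomial $A$-algebra, possibly in infinitely many variables. Let $R$ be its henselization along the kernel. Then $D\to B_0$ lifts to $R$, which is a filtered colimit of smooth $A$-algebras.

Part (b) follows from (a), since a smooth algebra and maps out of finitely presented algebras descend along filtered colimits.

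For (c), apply the hypothesis to the henselian pair $(R/\fc R,\fa(R/\fc R))$, and use
\[
R/(\fa\cap\fc R)=R/\fa\times_{R/(\fa+\fc R)}R/\fc R .
\]

For (d), part (b) shows that $u$ is liftable over $A/\fc$ for a nilpotent ideal $\fc$. Apply (c), and note that $\fa\cap\fc R$ is nilpotent.
\end{proof}

\begin{lem}\label{lem:adm}
Fix $u:B'\to B$ and a model $D$ of $B'$. Suppose that $D\to B$ factors as
\[
D\to\widehat Q\to Q/J\to B,
\]
where $Q$ is a localization of a smooth $A$-algebra and $\widehat Q=\varprojlim Q/J^n$. Then $u$ is admissible.
\end{lem}
\begin{proof}
Let $B\to R/\fa$ be given, with $\fa$ nilpotent. By formal smoothness, $Q\to R/\fa$ lifts to $R$. The lift kills a power of $J$, so it extends to $\widehat Q$. Hence $u$ is nil-liftable.

Let $\kappa$ be a residue field of $A$, and let $\Lambda$ be the $J$-adic completion of the noetherian ring $Q\otimes_A\kappa$. For a finite extension $\kappa'/\kappa$, the ring $\Lambda\otimes_\kappa\kappa'$ is a completion of the regular ring $Q\otimes_A\kappa'$, so it is regular. By Popescu's theorem, $\Lambda$ is a filtered colimit of smooth $\kappa$-algebras. The map $D\otimes_A\kappa\to B\otimes_A\kappa$ factors through $\Lambda$, so Lemma~\ref{lem:lift}(a) applies.
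\end{proof}

The next result glues liftability over a hypersurface and over its complement. No bound on torsion is required, because the last map absorbs the error.

\begin{prop}\label{prop:glue}
Fix $a\in A$ and maps $u_i:B_i\to B_{i-1}$ for $1\le i\le4$. Suppose that $u_1$ is liftable over $A/aA$, that $u_3$ is liftable over $A[1/a]$, and that $u_2$ and $u_4$ are nil-liftable. Then $B_4\to B_0$ is liftable.
\end{prop}
\begin{proof}
Let $D=A[z_1,\dots,z_p]/(r_1,\dots,r_q)$ be a model of $B_3$. Every smooth algebra is a retract of a standard smooth one \cite[Tag 07CH]{SP}. So $D[1/a]\to B_2[1/a]$ factors through an algebra
\[
A[1/a][z_1,\dots,z_n]/(f_1,\dots,f_c)
\]
in which $\Delta=\det(\partial f_i/\partial z_j)_{i,j\le c}$ is invertible. We may assume that the first $p$ variables are the generators of $D$: adjoin these as new variables, with equations expressing them in the old ones.

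Rescale the other variables and the $f_i$ by powers of $a$. We may then assume that $f_i\in A[z]$, and that the image of $z$ in $B_2[1/a]^n$ comes from some $b\in B_2^n$ with $f(b)=0$ whose first $p$ entries define $D\to B_2$. Choose $h\ge1$ such that
\begin{equation}\label{eq:h}
a^h\in\Delta(b)B_2\qquad\text{and}\qquad a^hr_l\in(f_1,\dots,f_c)A[z]\quad\text{for all }l.
\end{equation}

Now fix a henselian pair $(R,\fa)$ and a map $B_0\to R/\fa$. By Lemma~\ref{lem:lift}(c), the map $B_1\to R/\fa$ lifts to $R/(\fa\cap aR)$. We have $(\fa\cap aR)^{2h+2}\subseteq a^{2h+1}\fa$, and $u_2$ is nil-liftable. So $B_2\to R/\fa$ lifts to $R/a^{2h+1}\fa$. Let $\beta\in R^n$ lift the image of $b$. Then all $f_i(\beta)$ and $r_l(\beta)$ lie in $a^{2h+1}\fa$.

Set $\delta=\Delta(\beta)$. By \eqref{eq:h}, the ideal $\delta R$ contains an element of $a^h(1+a^{h+1}\fa)$, so it contains $a^h$. Thus $f(\beta)=\delta^2v$ for a vector $v$ with entries in $a\fa$.

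Let $M$ be the matrix $(\partial f_i/\partial z_j(\beta))_{i,j\le c}$, and let $M^*$ be its adjugate. For variables $w=(w_1,\dots,w_c)$, Taylor's formula gives
\[
f(\beta+\delta(w,0))=\delta^2v+\delta Mw+\delta^2H(w)=\delta M\bigl(w+M^*v+M^*H(w)\bigr),
\]
where $H$ has only terms of degree at least $2$. Modulo $a\fa$, the system $w+M^*v+M^*H(w)=0$ has the solution $w=0$, with Jacobian matrix the identity. The pair $(R,a\fa)$ is henselian, so this solution lifts to $R$. We obtain $\gamma\in R^n$ with $f(\gamma)=0$ and $\gamma\equiv\beta$ modulo $a\fa$.

Each $r_l(\gamma)$ lies in $a\fa$, and is killed by $a^h$ by \eqref{eq:h}. Hence $r_l(\gamma)^{h+1}=0$. These elements therefore generate a nilpotent ideal $\mathfrak n\subseteq\fa$, and $\gamma$ defines a lift $D\to R/\mathfrak n$ of $D\to R/\fa$. This lift extends to $B_3$. Finally, as $u_4$ is nil-liftable, $B_4\to R/\mathfrak n$ lifts to $R$.
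\end{proof}

\begin{thm}\label{thm:desing}
Fix a ring $A$ of dimension at most $d$. Every composite of $N(d)=(d+1)(2d+5)$ admissible maps is liftable.
\end{thm}
\begin{proof}
We argue by induction on $d\ge-1$. For $d=-1$ the ring is zero and there is nothing to prove. Let $d\ge0$, and let $u_i:B_i\to B_{i-1}$ be admissible for $1\le i\le N(d)$.

A residue field $\kappa(\p)$ is the filtered colimit of the rings $(A/\fc)[1/f]$, with $\fc\subseteq\p$ finitely generated and $f\notin\p$. By Lemma~\ref{lem:lift}(b), all the $u_i$ are liftable over one of these rings. The constructible topology is quasi-compact. So $\spec A$ is covered by finitely many constructible sets $E_j=\spec(A/\fc_j)[1/f_j]$ over which all the $u_i$ are liftable.

Let $V(\fb)$ be the union of the boundaries of the $E_j$ in the Zariski topology. A constructible set that contains a minimal prime is a neighborhood of it. Applying this to the $E_j$ and their complements, we see that $V(\fb)$ contains no minimal prime. Hence $\dim A/\fb\le d-1$.

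By induction, $B_{N(d-1)}\to B_0$ is liftable over $A/\fb$. It is then liftable over $A/\fb_0$ for a finitely generated ideal $\fb_0\subseteq\fb$. In any ring of dimension at most $d$, a finitely generated ideal has the same radical as an ideal with $d+1$ generators; this is R.~Heitmann's form of Kronecker's theorem \cite{Hei,Coq}. So $V(\fb_0)=V(a_0,\dots,a_d)$ for some $a_k\in A$. By Lemma~\ref{lem:lift}(d), the map $B_{N(d-1)+1}\to B_0$ is liftable over $A/(a_0,\dots,a_d)$.

The open set $\spec A[1/a_k]$ is disjoint from $V(\fb)$, so it meets each $E_j$ in an open and closed subset. Thus $A[1/a_k]_\red$ is a finite product of rings, each of which is an algebra over some $(A/\fc_j)[1/f_j]$. Every $u_i$ is therefore liftable over $A[1/a_k]_\red$. By Lemma~\ref{lem:lift}(d), every composite $u_iu_{i+1}$ is liftable over $A[1/a_k]$.

Suppose that $B_m\to B_0$ is liftable over $A/(a_0,\dots,a_k)$. Apply Proposition~\ref{prop:glue} over $A/(a_0,\dots,a_{k-1})$, with $a=a_k$, to the four maps
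\[
B_m\to B_0,\qquad u_{m+1},\qquad u_{m+2}u_{m+3},\qquad u_{m+4}.
\]
It shows that $B_{m+4}\to B_0$ is liftable over $A/(a_0,\dots,a_{k-1})$. Doing this for $k=d,\dots,0$ uses $N(d-1)+1+4(d+1)=N(d)$ maps in all, and completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Combine Lemma~\ref{lem:adm}, Theorem~\ref{thm:desing} and Lemma~\ref{lem:lift}(a).
\end{proof}

\begin{prop}\label{prop:val}
Fix a valuation ring $(V,\m)$ whose primes satisfy the descending chain condition. For every infinite sequence $B_0\leftarrow B_1\leftarrow\cdots$ of admissible maps of $V$-algebras, some composite $B_m\to B_0$ is liftable.
\end{prop}
\begin{proof}
By induction on primes, we may assume the result for $V_\p$ whenever $\p\ne\m$. By Lemma~\ref{lem:lift}(b), the map $B_1\to B_0$ is liftable over $V/aV$ for some $a\in\m$. The ring $V[1/a]$ is zero or equals $V_\p$ for some $\p\ne\m$. So some $B_m\to B_2$ is liftable over $V[1/a]$. By Proposition~\ref{prop:glue}, the map $B_{m+1}\to B_0$ is liftable.
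\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}
We first construct charts. No assumption on the diagonal is needed for this.

\begin{prop}\label{prop:chart}
Fix a ring $A$ that has finite-dimensional local rings, or is a valuation ring as in Proposition~\ref{prop:val}. Let $X$ satisfy \emph{(1)--(4)} and \emph{(Coh)} over $\spec A$; for noetherian $A$, condition \emph{(4)} may be restricted as in Theorem~\ref{thm:A}. Let $t$ be a closed point of a finitely presented affine $X$-scheme $T$. Then there are a finitely presented, formally smooth, affine $X$-scheme $U$, a field extension $k/\kappa(t)$, and an $X$-morphism $\spec k\to U$.
\end{prop}
\begin{proof}
If $A$ is a noetherian G-ring, first replace $T$ by $\spec\kappa(t)$. In all cases, let $T\hookrightarrow T'$ be a finitely presented versal extension (Lemma~\ref{lem:versal}). Set $C_0=\mathcal O_{T',t}$, and let $g_0$ be the maximal pair on $C_0$ given by the zero ideal and the $X$-structure. Let $B_0$ be a strict henselization of $C_0$, with residue field $k$.

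\emph{Claim.} There are a local ring $Q$ of a smooth $A$-algebra, a local map $Q\to B_0$, and a maximal pair $(I,\xi)$ on $Q$ whose pullback to $B_0$ is that of $g_0$.

Suppose that we have a local ring $C_n$ of a finitely presented $A$-algebra, a maximal pair $g_n$ on $C_n$, and a strict henselization $B_n$ of $C_n$. Write $C_n=Q_n/J_n$, where $Q_n$ is a local ring of an affine space over $A$ and $J_n$ is finitely generated. Proposition~\ref{prop:formal} gives a local-\'etale $Q_n$-algebra $Q_n'$ and a maximal pair on $\widehat{Q_n'}$. Choose a local $C_n$-algebra map $Q_n'/J_nQ_n'\to B_n$.

If $A$ is a noetherian G-ring, we stop at $n=0$. Here $C_0$ is artinian and of finite type over $A$, so only the most restricted form of (4) has been used. The ring $Q_0'$ is a G-ring \cite[Tag 07PV]{SP}, so $A\to\widehat{Q_0'}$ is regular. The Claim follows from Popescu's theorem and Lemma~\ref{lem:pairs}(c).

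Otherwise, use Lemma~\ref{lem:pairs}(c) to descend the pair on $\widehat{Q_n'}$ to a maximal pair $g_{n+1}$ on a local ring $C_{n+1}$ of a finitely presented $A$-algebra. The local map
\[
C_{n+1}\to\widehat{Q_n'}\to Q_n'/J_nQ_n'\to B_n
\]
extends to a strict henselization $B_{n+1}$ of $C_{n+1}$. The pairs $g_{n+1}$ and $g_n$ have the same pullback to $B_n$. If $A$ is noetherian, then so are all these rings.

Let $\p\in\spec A$ be the image of $t$. By Lemma~\ref{lem:adm}, we have built a sequence $B_0\leftarrow B_1\leftarrow\cdots$ of admissible maps of $A_\p$-algebras. By Theorem~\ref{thm:desing} or Proposition~\ref{prop:val}, some $B_m\to B_0$ is liftable. Since $B_0=Q_0^{\sh}/J_0Q_0^{\sh}$, this map lifts to a local map $B_m\to Q_0^{\sh}$. Pull $g_m$ back to $Q_0^{\sh}$ and descend it to a local-\'etale $Q_0$-algebra $Q$, using Lemma~\ref{lem:pairs}(b) and (c). This proves the Claim.

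The Claim gives maps of $X$-rings $Q/I\to B_0\to k$. We show that $\Exal_X(Q/I,k)=0$. Let $E$ be an $X$-extension of $Q/I$ by $k$. By formal smoothness, $Q\to Q/I$ lifts to $E$. The lift kills $I$, by Lemma~\ref{lem:pairs}(a). So $E$ is split as an extension of $A$-algebras:
\[
E=Q/I\times_kk[\epsilon].
\]
Give $k[\epsilon]$ the $X$-structure induced from $E$. Then this is a fiber product of $X$-rings. To trivialize $E$, it therefore suffices to extend $\spec k\to\spec Q/I$ to an $X$-morphism on $\spec k[\epsilon]$.

The map $\spec k\to T'$ factors through $T$. Push out the $X$-extension $\spec k[\epsilon]$ along $\spec k\to T$, and use the versality of $T'$. This extends $\spec k\to T'$ to an $X$-morphism $\spec k[\epsilon]\to T'$. The extension lifts to $\spec B_0$, which is formally \'etale over $T'$. Composing with $\spec B_0\to\spec Q/I$ gives what we need.

By (2), the $X$-ring $Q/I$ is the local ring at a point $u$ of a finitely presented affine $X$-scheme $U$. The module $\kappa(u)$ is a direct summand of $k$, so $\Exal_X(U,\kappa(u))=0$ by \eqref{eq:loc}. We conclude by Corollary~\ref{cor:open}.
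\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
\emph{Necessity.} Let $X$ be algebraic and locally of finite presentation. Conditions (1) and (2) are standard, and (3) is \cite[Prop.~2.1]{Wis}. By \cite[Thm.~1.5, Rem.~1.7]{Ols}, automorphisms, deformations and a $1$-step obstruction theory are given by $\Ext^i(L\xi^*L_{X/S},-)$ for $i=-1,0,1$. Represent $L\xi^*L_{X/S}$ by a bounded above complex $P^\bullet$ of free modules. Then $\Ext^i$ is the cokernel of $\Hom(P^{1-i},-)\to\Hom(P^{-i}/dP^{-i-1},-)$. This gives (5) and (6).

For (4), take a compatible system $\xi_n\in X(C/J^nC)$. After enlarging $C$, the object $\xi_1$ lifts to an affine scheme $W$ that is smooth over $X$. By smoothness the $\xi_n$ then lift compatibly, and we get a map $\spec\widehat C\to W$. This proves essential surjectivity. The same argument, applied to the algebraic space of isomorphisms between two objects of $X(\widehat C)$, proves fullness. Applied to the equalizer of two isomorphisms, it proves faithfulness.

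\emph{Sufficiency.} The question is Zariski local on $S$, so let $S=\spec A$. Suppose first that $X$ satisfies (1)--(4) and (Coh), and that its diagonal is representable by algebraic spaces. Let $U$ be the disjoint union of a set of representatives of the finitely presented, formally smooth, affine $X$-schemes. For a finitely presented affine $X$-scheme $T$, the map $U\times_XT\to T$ is formally smooth and locally of finite presentation, hence smooth. Its image is open and, by Proposition~\ref{prop:chart}, contains all closed points. So it is surjective. By (2), the map $U\to X$ is smooth and surjective. Thus $X$ is algebraic and locally of finite presentation.

Now let $X$ satisfy (1)--(6). It satisfies (Coh) by Lemma~\ref{lem:coh}, so it remains to treat the diagonal. By (2), we need only show that $Y=\Isom_T(\xi_1,\xi_2)$ is an algebraic space when $T$ is affine and finitely presented over $S$ and $\xi_1,\xi_2\in X(T)$.

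Conditions (1)--(4), including the restricted forms of (4), are stable under $2$-fiber products. So they hold for $Y$, over $T$ and over $S$. By \cite[Prop.~6.9 and \S7]{Hal}, we have $\Aut_{Y/T}=0$ and $\Def_{Y/T}=\Aut_{X/S}$, and $\Def_{X/S}$ is a $1$-step obstruction theory for $Y/T$. Hence $Y/T$ satisfies (5) and (6), and so it satisfies (Coh). The functors $\Der_Y$ and $\Exal_Y$ do not depend on the base, so $Y$ also satisfies (Coh) over $S$.

The same reasoning applies to the equalizer $Y'\subseteq T'$ of two $T$-morphisms $T'\to Y$, where $T'$ is affine and finitely presented over $T$. A subsheaf of a scheme has representable diagonal, so $Y'$ is an algebraic space by the case already treated. Thus the diagonal of $Y$ is representable. That case now shows that $Y$ is an algebraic space, and then that $X$ is algebraic.
\end{proof}

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}
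Both counterexamples come from one construction. Fix an affine scheme $S'$, \'etale over $S$, and a scheme $Y$ locally of finite presentation over $S'$. Let $X_Y\subseteq S'$ be the subfunctor of those $T\to S'$ for which $T_\red\to S'$ lifts to $Y$ \'etale locally.

\begin{lem}\label{lem:XY}
The functor $X_Y$ satisfies \emph{(1)--(3)}, \emph{(5)} and \emph{(6)} over $S$. If it is algebraic, then it is an open subscheme of $S'$.
\end{lem}
\begin{proof}
It is clearly an \'etale sheaf. It is limit preserving because reduction commutes with filtered colimits, and because \'etale covers and maps to $Y$ descend along them. Membership in $X_Y$ depends only on $T_\red$, so $X_Y\to S'$ and $X_Y\to S$ are formally \'etale. This gives (3) \cite[Lem.~1.5(6)]{Hal}. It also gives (5) and (6), with all the functors equal to zero. If $X_Y$ is algebraic, then $X_Y\to S'$ is an \'etale monomorphism, hence an open immersion.
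\end{proof}

A noetherian local ring $H$ has the \emph{approximation property} if every finite system of polynomial equations over $H$ with a solution in $\widehat H$ has a solution in $H$. Henselian local G-rings have this property \cite[Tag 07QY]{SP}. Conversely, a ring with this property is excellent \cite{Rot}. We also use that a noetherian local ring is a G-ring if and only if its reduction is one, and if and only if its strict henselization is one (\cite[Thm.~32.2]{Mat}, \cite[Tag 07QR]{SP}).

\begin{proof}[Proof of Theorem~\ref{thm:B}(i)]
Choose an affine open $\spec A\subseteq S$ and a maximal ideal $\m$ of $A$ such that $A_\m$ is not a G-ring. Then $H=(A_\m^{\sh})_\red$ is not a G-ring. So some finite system of equations over $H$ has a solution in $\widehat H$ and none in $H$. Its coefficients come from an affine \'etale neighborhood $(S',\m')$ of $\m$, where $S'=\spec A'$ and $\m'$ is a closed point. Let $D$ be the $A'$-algebra defined by the system. Set
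\[
Y=\spec D\amalg(S'\setminus\{\m'\}),\qquad X=X_Y .
\]

Let $B$ be a complete noetherian local ring. We claim that every map $\spec B\to S'$ belongs to $X$. This is clear if the closed point does not map to $\m'$. If it does, there is a local $A'$-algebra map from $H$ to $B'=(B^{\sh})_\red$. Hence there is a map $D\to\widehat H\to\widehat{B'}$. Since $B'$ is a henselian G-ring, there is an $A'$-algebra map $D\to B'$. It descends to an \'etale cover of $\spec B_\red$, which proves the claim.

The claim also applies to the artinian quotients of $B$. So $X$ inherits the asserted effectivity from the scheme $S'$.

The claim shows, too, that $X$ contains every field-valued point of $S'$. If $X$ were algebraic, then $X=S'$ by Lemma~\ref{lem:XY}. As $H$ is reduced and strictly henselian, the map $\spec H\to S'$ would lift to $Y$, and necessarily to $\spec D$. This contradicts the choice of $D$.
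\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(ii)]
If the descending chain condition holds, then Proposition~\ref{prop:chart} applies to $V$. The proof of sufficiency in \S\ref{sec:A} uses nothing else about the base.

Otherwise, let $\p_0\supsetneq\p_1\supsetneq\cdots$ be primes of $V$, and choose $b_i\in\p_i\setminus\p_{i+1}$. The ideals of $V$ are totally ordered, so every power of $b_i$ divides $b_{i+1}$. Take $S'=\spec V$, $Y=\coprod_i\spec V/b_iV$ and $X=X_Y$. For a $V$-algebra $B$, the set $X(B)$ is a point if some $b_i$ is nilpotent in $B$, and is empty otherwise.

Let $B_1\leftarrow B_2\leftarrow\cdots$ be surjections with nilpotent kernels. If $b_i$ is nilpotent in $B_1$, then it is nilpotent in each $B_n$. So $b_{i+1}$ is zero in each $B_n$, and hence in $\varprojlim B_n$. Thus $X(\varprojlim B_n)=\varprojlim X(B_n)$, and in particular (4) holds.

If $X$ were algebraic, it would be an open subscheme of $\spec V$ containing the closed point, by Lemma~\ref{lem:XY}. It would then be all of $\spec V$. But no $b_i$ is nilpotent in $V$.
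\end{proof}

\begin{thebibliography}{AHHR}
\bibitem[AHHR]{AHHR} J.~Alper, D.~Halpern-Leistner, J.~Hall and D.~Rydh, \emph{Artin algebraization for pairs with applications to the local structure of stacks and Ferrand pushouts}, arXiv:2205.08623.
\bibitem[Art69]{Art69} M.~Artin, \emph{Algebraization of formal moduli I}, Global Analysis (Papers in Honor of K.~Kodaira), Univ. Tokyo Press, 1969, 21--71.
\bibitem[Art74]{Art74} M.~Artin, \emph{Versal deformations and algebraic stacks}, Invent. Math. 27 (1974), 165--189.
\bibitem[Aus]{Aus} M.~Auslander, \emph{Coherent functors}, Proc. Conf. Categorical Algebra (La Jolla, 1965), Springer, 1966, 189--231.
\bibitem[CJ]{CJ} B.~Conrad and A.~J.~de Jong, \emph{Approximation of versal deformations}, J. Algebra 255 (2002), 489--515.
\bibitem[Coq]{Coq} T.~Coquand, \emph{Sur un th\'eor\`eme de Kronecker concernant les vari\'et\'es alg\'ebriques}, C. R. Math. Acad. Sci. Paris 338 (2004), 291--294.
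\bibitem[Elk]{Elk} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) 6 (1973), 553--603.
\bibitem[EG]{EG} M.~Emerton and T.~Gee, \emph{``Scheme-theoretic images'' of morphisms of stacks}, arXiv:1506.06146.
\bibitem[Fle]{Fle} H.~Flenner, \emph{Ein Kriterium f\"ur die Offenheit der Versalit\"at}, Math. Z. 178 (1981), 449--473.
\bibitem[Gro]{Gro} A.~Grothendieck, \emph{Cat\'egories cofibr\'ees additives et complexe cotangent relatif}, Lecture Notes in Math. 79, Springer, 1968.
\bibitem[Hal]{Hal} J.~Hall, \emph{Openness of versality via coherent functors}, arXiv:1206.4182.
\bibitem[HR]{HR} J.~Hall and D.~Rydh, \emph{Artin's criteria for algebraicity revisited}, Algebra Number Theory 13 (2019), 749--796.
\bibitem[Hei]{Hei} R.~Heitmann, \emph{Generating non-Noetherian modules efficiently}, Michigan Math. J. 31 (1984), 167--180.
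\bibitem[Mat]{Mat} H.~Matsumura, \emph{Commutative ring theory}, Cambridge Univ. Press, 1986.
\bibitem[Ols]{Ols} M.~Olsson, \emph{Deformation theory of representable morphisms of algebraic stacks}, Math. Z. 253 (2006), 25--62.
\bibitem[Rot]{Rot} C.~Rotthaus, \emph{Rings with approximation property}, Math. Ann. 287 (1990), 455--466.
\bibitem[Sch]{Sch} M.~Schlessinger, \emph{Functors of Artin rings}, Trans. Amer. Math. Soc. 130 (1968), 208--222.
\bibitem[SP]{SP} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.
\bibitem[Wis]{Wis} J.~Wise, \emph{Obstruction theories and virtual fundamental classes}, arXiv:1111.4200.
\end{thebibliography}
\end{document}
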